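\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\num}{\par\medskip\noindent\refstepcounter{equation}\theequation.\ }
\newcommand{\head}[1]{\num\textbf{#1.}\ }
\newcommand{\minor}[1]{\num\emph{#1.}\ }
\newcommand{\claim}[1]{\num\textbf{#1. ---}\ }
\newcommand{\pf}{\par\smallskip\noindent\emph{Proof.}\ }
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\pr}{\operatorname{pr}}

\title{Moments of zeta functions of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the moments, on the critical line, of the zeta function of a
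random smooth plane curve over a fixed finite field $\F_q$, as the degree $d$
grows. For every $r$, and every $q$ large in terms of $r$, the $r$th moment is
given by the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith, with all
lower order terms and an error exponentially small in $d$. The main input is a
vanishing theorem for the cohomology of the complement of the discriminant with
large symplectic coefficients, in a range proportional to the dimension of the
linear system. We prove it by restricting to reducible curves and using the
integrality of Frobenius eigenvalues.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $U_d$ be the complement of the discriminant in the linear system of plane
curves of degree $d$. We are interested in a random member of $U_d(\F_q)$, with
$q$ fixed and $d\to\infty$. Limit theorems in this regime, beginning with
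Poonen's \cite{Po} and its motivic counterpart due to Vakil and Wood \cite{VW},
concern properties that are governed by points of small degree. The values of
the zeta function on the critical line are different. They depend on points of
degree up to the genus, which is comparable to $\dim U_d$. We prove three
theorems.

\smallskip\noindent\textbf{I.} \emph{(Theorem~\ref{T:mom}, moments of zeta
functions, \S\ref{S:end})} For $q$ large in terms of $r$, we give an asymptotic
formula for the average of a product of $r$ values of the zeta function on the
critical line.

\smallskip\noindent\textbf{II.} \emph{(Theorem~\ref{T:van}, vanishing of
cohomology, \S\ref{S:van})} If a partition $\lambda$ has bounded parts and size
at least a constant times $d^2$, then the symplectic local system $\V_\lambda$
on $U_d$ has no cohomology below a constant times $d^2$.

\smallskip\noindent\textbf{III.} \emph{(Theorem~\ref{T:betti}, Betti numbers,
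\S\ref{S:betti})} In every characteristic, the total Betti number of
$\V_\lambda$ is at most its rank times an exponential in $\dim U_d$.

\smallskip
Theorem \textbf{I} follows from \textbf{II}, \textbf{III}, and a sieve
(\S\ref{S:sieve}) that treats the remaining $\lambda$. Sections
\ref{S:van}, \ref{S:betti} and \ref{S:sieve} can be read almost independently.

\head{Notation and background}
Write $S_d$ for the space of ternary forms of degree $d$, and $P_d$ for its
projectivization, of dimension $N=d(d+3)/2$. The smooth curves form an affine
open subscheme $\iota\colon U_d\hookrightarrow P_d$, and have genus
$g=(d-1)(d-2)/2$. For $C\in U_d(\F_q)$, the zeta function has the form
\[
Z_C(u)=\frac{\cL_C(\sqrt q\,u)}{(1-u)(1-qu)},\qquad
\cL_C(z)=\det(1-z\Theta_C)=z^{2g}\cL_C(1/z),
\]
where $\Theta_C$ is a conjugacy class in $\mathrm{USp}(2g)$. The critical line
is $|z|=1$, and the central value is $\cL_C(1)$.

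For a closed point $x\in\PP^2_{\F_q}$, put $q_x=q^{\deg x}$. In the limit, a
smooth curve passes through $x$ with probability
$\rho_x=(q_x+1)/(q_x^2+q_x+1)$ \cite{Po,BDFL}. Treating these events as
independent leads to the Euler product
\[
\cZ(z_1,\dots,z_r)=\prod_{i=1}^r(1-u_i)(1-qu_i)\,
\prod_x\Bigl(1-\rho_x+\rho_x\prod_{i=1}^r\frac1{1-u_i^{\deg x}}\Bigr),
\qquad u_i=\frac{z_i}{\sqrt q}.
\]
It converges near $0$. For $q$ large, the function
$A(z)=\cZ(z)\prod_{i\le j}(1-z_iz_j)$ extends holomorphically to
$|z_i|\le q^{1/8}$ and is close to $1$ there (Lemma~\ref{L:euler}). This gives
the meromorphic continuation of $\cZ$.

\head{Moments} Here is the main result.

\claim{Theorem}\label{T:mom}
\emph{For each $r\ge1$ there are $q_0(r)$ and $d_0(r)$ with the following
property. For every prime power $q\ge q_0(r)$, every $d\ge d_0(r)$, and all
$|z_1|=\dots=|z_r|=1$,
\begin{equation}\label{E:main}
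\frac1{\#U_d(\F_q)}\sum_{C\in U_d(\F_q)}\prod_{i=1}^r\cL_C(z_i)
=\sum_{\epsilon\in\{\pm1\}^r}\cZ(z_1^{\epsilon_1},\dots,z_r^{\epsilon_r})
\prod_{i=1}^r z_i^{(1-\epsilon_i)g}+O(q^{-d/1000}),
\end{equation}
with an absolute implied constant. The poles of the individual terms on the
right cancel in the sum.}

\claim{Corollary}\label{C:central}
\emph{For $q\ge q_0(r)$ and $d\ge d_0(r)$, the average of $\cL_C(1)^r$ over
$U_d(\F_q)$ is $Q_r(g)+O(q^{-d/1000})$. Here $Q_r$ is a polynomial, depending on
$q$, with leading term}
\[
A(1,\dots,1)\prod_{j=1}^r\frac{j!}{(2j)!}\cdot(2g)^{r(r+1)/2}.
\]

\minor{Remarks}
(i) The right side of \eqref{E:main} is what the recipe of \cite{CFKRS} produces
for this family: average the coefficients, then symmetrize using the functional
equation. The product of factorials is the Keating--Snaith constant for
symplectic symmetry.

(ii) There is no condition on the characteristic. However, $q_0$ depends on $r$,
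so we do not obtain a single field that works for all moments.

(iii) The error is exponentially small in $d$, while the main term is polynomial
in $d$. The error is not a negative power of $\#U_d(\F_q)$. Banerjee's secondary
terms for the motive of $U_d$, whose codimension is linear in $d$ \cite{Ba},
suggest that one should not expect such a power.

\minor{First motivation: Bertini statistics}
Poonen showed that a random form defines a smooth curve with limiting
probability $\zeta_{\PP^2}(3)^{-1}$. Vakil and Wood proved the analogous
statement in the Grothendieck ring and conjectured the homological stability
behind it, which was established in \cite{To,Au}. Bucur, David, Feigon and
Lal\'in found the limiting distribution of $\#C(\F_q)$ \cite{BDFL}. Howe
computed the limiting average of each fixed Taylor coefficient of
$\prod_i\cL_C(z_i)$, for hypersurface sections of any dimension \cite{Ho}. These
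results identify $\cZ$ as a formal power series. They do not control the
coefficients of degree comparable to $d^2$, and we know of no earlier asymptotic
on the critical line, even for $r=1$.

\minor{Second motivation: hyperelliptic curves}
If $q\to\infty$ with $d$ fixed, the moments are given by the equidistribution
theorem of Deligne and Katz--Sarnak \cite{KS}. For fixed $q$, Sawin proposed
expanding moments in irreducible characters of the monodromy group and deducing
the recipe from a vanishing of cohomology \cite{Sa}. For hyperelliptic curves
and large odd $q$, all moments were obtained by
Bergstr\"om--Diaconu--Petersen--Westerland \cite{BDPW} and
Miller--Patzt--Petersen--Randal-Williams \cite{MPPR}, through uniform
homological stability for braid groups. Wang has described the stability
statements that would suffice for other geometric families \cite{Wa}.

We use the character expansion of these papers. The rest of that method does not
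carry over. The Betti number bounds are exponential in $d^2$, so one needs to
control cohomology in a range quadratic in $d$, while the stable ranges in
\cite{To,Au} are linear in $d$.

\head{Cohomology of the discriminant complement}
Let $\pi$ be the universal curve over $U_d$, and let $\ell\nmid q$ be prime. The
sheaf $R^1\pi_*\Ql(1/2)$ is pure of weight $0$ and has monodromy in $\Sp_{2g}$.
A partition $\lambda$ with at most $g$ parts gives an irreducible representation
$V_\lambda$ of $\Sp_{2g}$, with character $\chi_\lambda$, and hence a lisse sheaf
$\V_\lambda$ of weight $0$ on $U_d$. We write $|\lambda|=\sum\lambda_i$.

\claim{Theorem}\label{T:van}
\emph{Let $d\ge5$, $1\le e<d/2$, and let $q$ be any prime power. If
$\lambda_1\le r$ and $|\lambda|\ge6rde$, then}
\[
H^j(U_{d,\Fb},\V_\lambda)=0\qquad\text{for } j\le e^2/2 .
\]

\claim{Theorem}\label{T:betti}
\emph{There is an absolute constant $C$ such that, for all $d\ge3$, all $q$ and
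all $\lambda$,}
\[
\sum_j\dim H^j(U_{d,\Fb},\V_\lambda)\le C^{d^2}\dim V_\lambda .
\]

Both theorems also hold over $\mathbb C$, by comparison with large
characteristic.

The idea behind Theorem~\ref{T:van} is as follows. A class of low degree is
detected on any linear subspace $h\cdot P_e$ of the discriminant, where $h$ is a
smooth curve of degree $d-e$. Now let $h$ vary. The class is invariant under
monodromy. But along this subspace, $\V_\lambda$ breaks into large
representations of the symplectic group of $h$, tensored with sheaves that are
integral and of small weight. Such a sheaf cannot be dual to a large
representation, because the general $h$ is ordinary. So there are no invariants.
We never need to understand the singularities of the discriminant. Playing
integrality against unit roots goes back to Deligne and Katz
\cite[Exp.~XXI]{SGA7}.

We do not prove the following, but the argument suggests it.

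\claim{Conjecture A}
\emph{Theorem~\ref{T:mom} holds, with the appropriate Euler product and symmetry
type, for the vanishing cohomology of the smooth hypersurface sections of any
fixed smooth projective variety of dimension at least two.}

\section{Notation for characters and Euler products}\label{S:not}

In \S\S\ref{S:not}, \ref{S:sieve} and \ref{S:end}, the integer $r$ is fixed, and
$q$ and $d$ are large in terms of $r$. The symbol $C_r$ denotes a constant
depending only on $r$, which may change from line to line. For
$a\in\mathbb Z_{\ge0}^r$, we put $|a|=\sum a_i$ and write $[z^a]\Phi$ for the
coefficient of $z^a$ in $\Phi$.

\head{The character expansion}
Put
\[
D(z)=\prod_{i<j}(z_i-z_j)\prod_{i\le j}(1-z_iz_j),\qquad
P_C(z)=D(z)\prod_i\cL_C(z_i).
\]
The Weyl group $W$ of $\Sp_{2r}$ permutes and inverts the $z_i$. Up to sign,
$(z_1\cdots z_r)^{-r}D$ is its Weyl denominator. For $a_1>\dots>a_r\ge0$, define
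\[
s_a(z)=\frac{(z_1\cdots z_r)^{g+r}}{D(z)}\sum_{w\in W}\operatorname{sgn}(w)\,
w\Bigl(\prod_i z_i^{a_i-g-r}\Bigr).
\]
By Weyl's character and dimension formulas, $s_a$ is a Laurent polynomial, and
\begin{equation}\label{E:sbound}
|s_a(z)|\le\bigl(2(|a|+g+r)\bigr)^{r^2}\qquad\text{when all }|z_i|=1.
\end{equation}
The functional equation shows that $(z_1\cdots z_r)^{-g-r}P_C$ is anti-invariant
under $W$. Hence
\begin{equation}\label{E:expand}
\prod_i\cL_C(z_i)=\sum_{g+r>a_1>\dots>a_r\ge0}\bigl([z^a]P_C\bigr)\,s_a(z).
\end{equation}
The symplectic dual Cauchy identity (see \cite[Lemma~4]{BG}) identifies these
coefficients:
\begin{equation}\label{E:cauchy}
[z^a]P_C=\pm\chi_\lambda(\Theta_C),
\end{equation}
where $\lambda$ has columns of lengths $a_i-(r-i)$, and the sign does not depend
on $C$. In particular $\lambda_1\le r$ and $|\lambda|=|a|-r(r-1)/2$.

\head{The Euler product}
We add a variable $v$, which will keep track of singular points. Put
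\[
M_x(z,v)=1-q_x^{-1}+\bigl(q_x^{-1}-v^{\deg x}q_x^{-3}\bigr)
\prod_i\frac1{1-u_i^{\deg x}},\qquad M=\prod_xM_x .
\]
Let $\cD$ be the polydisc $|z_i|\le q^{1/8}$, $|v|\le q^{1/8}$.

\claim{Lemma}\label{L:euler}
\emph{The series
$\widetilde A(z,v)=M\prod_i(1-u_i)(1-qu_i)\prod_{i\le j}(1-z_iz_j)$ is
holomorphic on a neighborhood of $\cD$, and equals $1+O_r(q^{-1/8})$ on $\cD$.
Moreover $\widetilde A(z,1)=A(z)/\zeta_{\PP^2}(3)$.}

\pf Put $t_i=u_i^{\deg x}$, so that $|t_i|\le q_x^{-3/8}$ on $\cD$. Then
\[
M_x\prod_i(1-t_i/q_x)\prod_{i\le j}(1-t_it_j/q_x)=1+O_r(q_x^{-17/8}).
\]
There are at most $2q^{2n}$ closed points of degree $n$, so the product over $x$
converges to $1+O_r(q^{-1/8})$, with room to enlarge $\cD$. The factors we have
removed are $Z_{\PP^2}(u_i/q)$ and $Z_{\PP^2}(z_iz_j/q^2)$, where
$Z_{\PP^2}(t)^{-1}=(1-t)(1-qt)(1-q^2t)$. After multiplying by
$\prod(1-u_i)(1-qu_i)\prod(1-z_iz_j)$, these are also $1+O_r(q^{-1/8})$ on $\cD$.
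Finally, $M_x(z,1)$ is $1-q_x^{-3}$ times the local factor of $\cZ$. \qed

\smallskip
Put $B(z)=D(z)\cZ(z)=A(z)\prod_{i<j}(z_i-z_j)$. Cauchy's estimate gives
\begin{equation}\label{E:Bbound}
|[z^a]B|\le q^{r^2-|a|/8}.
\end{equation}
The series $B$ is antisymmetric under permutations, and inverting $z_i$
multiplies $D$ by $-z_i^{-2r}$. It follows that
\begin{equation}\label{E:mainterm}
\sum_{a_1>\dots>a_r\ge0}\bigl([z^a]B\bigr)\,s_a(z)
=\sum_{\epsilon\in\{\pm1\}^r}\cZ(z_1^{\epsilon_1},\dots,z_r^{\epsilon_r})
\prod_iz_i^{(1-\epsilon_i)g}.
\end{equation}
The left side is holomorphic near the unit torus, which explains the
cancellation of poles in \eqref{E:main}. To prove Theorem~\ref{T:mom}, we must
compare the average of $[z^a]P_C$ with $[z^a]B$.

\section{Vanishing of cohomology}\label{S:van}

This section proves Theorem~\ref{T:van}. We assemble five lemmas, and combine
them in \S\ref{P:van}. The first is the weak Lefschetz theorem. It holds for
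\emph{every} linear subspace, including those inside the discriminant.

\claim{Lemma}\label{L:lef}
\emph{Let $\V$ be a lisse sheaf on $U_d$ over an algebraically closed field, and
put $K=R\iota_*\V$. For linear subspaces $L'\subset L\subset P_d$, the map
$H^j(L,K)\to H^j(L',K)$ is bijective for $j<\dim L'$ and injective for
$j=\dim L'$.}

\pf The complex $K[N]$ lies in ${}^pD^{\ge0}$. Restriction to a hyperplane has
perverse amplitude in $[-1,0]$, so $K|_L[\dim L]\in{}^pD^{\ge0}$. If $L'$ is a
hyperplane in $L$, Artin's vanishing theorem gives $H^j_c(L\setminus L',K)=0$ for
$j<\dim L$ \cite[\S4.1]{BBD}. The general case follows by iteration. \qed

\minor{Integral sheaves}\label{D:bounded}
Call a constructible sheaf on a variety over $\F_q$ \emph{$w$-bounded} if it is
mixed of weights $\le w$ and its Frobenius eigenvalues at closed points are
algebraic integers. This property passes to pullbacks, subquotients and
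extensions. If $\mathcal F$ is $w$-bounded and $p$ is a morphism of varieties,
then $R^ap_!\mathcal F$ is $(w+a)$-bounded. These are Deligne's theorems on
weights \cite[3.3.1]{De} and on integrality \cite[Exp.~XXI, 5.2.2]{SGA7}.

\claim{Lemma}\label{L:int}
\emph{The sheaf $R^b\iota_*\V_\tau(-|\tau|/2)$ on $P_d$ is
$2(b+|\tau|)$-bounded.}

\pf Put $s=|\tau|$. Let $X$ be the $s$-fold fiber power of the universal curve
over $U_d$, and $F\colon X\to P_d$ the projection. The sheaf $\V_\tau(-s/2)$ is a
direct summand of $(R^1\pi_*\Ql)^{\otimes s}$. Since $R\pi_*\Ql$ is the sum of its
shifted cohomology sheaves, the K\"unneth formula shows that our sheaf is a
direct summand of $R^{b+s}F_*\Ql$. So it suffices to show that $R^iF_*\Ql$ is
$2i$-bounded.

By de Jong's theorem \cite{dJ}, there is an alteration $X'\to X$ such that $X'$
is the complement of a strict normal crossings divisor $\bigcup D_t$ in a smooth
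variety, with a proper map $\overline F$ to $P_d$. As $X$ is smooth, the trace map
makes $R^iF_*\Ql$ a summand of the corresponding sheaf for $X'$. The latter is
the abutment of a spectral sequence with terms
$\bigoplus_{|I|=n}R^{i-n}(\overline F|_{D_I})_*\Ql(-n)$, where
$D_I=\bigcap_{t\in I}D_t$. These terms are $(i+n)$-bounded, and $n\le i$. \qed

\smallskip
From now on, let $g'$ be the genus of a smooth curve of degree $d-e$, and put
$k=g-g'\le de$. Write $V'_\mu$ for the irreducible representations of
$\Sp_{2g'}$.

\claim{Lemma}\label{L:branch}
\emph{If $\lambda_1\le r$, there is an identity
\[
V_\lambda=\sum_{\mu,\tau}c_{\mu\tau}\,V'_\mu\otimes V_\tau,\qquad
c_{\mu\tau}\in\mathbb Z,
\]
in the representation ring of $\Sp_{2g'}\times\Sp_{2k}$, in which every term has
$|\mu|\ge|\lambda|-3rk$ and $|\tau|\le rk$. Here $V_\lambda$ and $V_\tau$ are
restricted from $\Sp_{2g}$.}

\pf Write the standard representation of $\Sp_{2g}$ as $H=E\oplus E^\perp$, with
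$\dim E=2g'$. Under restriction from $\Sp_{2n}$ to $\Sp_{2n-2}$, a highest weight
$\lambda$ gives only highest weights $\mu$ with
$\lambda_i\ge\mu_i\ge\lambda_{i+2}$ \cite[Thm.~8.1.5]{GW}. Thus $V_\lambda$ is a
sum of terms $V'_\mu\otimes V_\nu(E^\perp)$ with $|\mu|\ge|\lambda|-2rk$ and
$\nu_1\le r$. As $\nu$ has at most $k$ parts, $|\nu|\le rk$.

By triangularity, $V_\nu(E^\perp)$ is an integer combination of products of
exterior powers of $E^\perp$, of total degree at most $|\nu|$. Substitute
$\Lambda^sE^\perp=\sum_n(-1)^n\operatorname{Sym}^nE\otimes\Lambda^{s-n}H$. This
expresses $V_\nu(E^\perp)$ in terms of products of a summand of $E^{\otimes n}$
with a $V_\tau$, where $n+|\tau|\le rk$. Finally, tensoring $V'_\mu$ with
$E^{\otimes n}$ lowers $|\mu|$ by at most $n$. \qed

\minor{Reducible curves}
Put $U'=U_{d-e}$, with its local systems $\V'_\mu$. Consider
\[
\sigma\colon U'\times P_e\to P_d,\quad(h,h')\mapsto hh',\qquad
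\pr\colon U'\times P_e\to U'.
\]
The map $\sigma$ identifies each fiber of $\pr$ with a linear subspace of
dimension $e(e+3)/2$.

\claim{Lemma}\label{L:trace}
\emph{For each $b$, the sheaf $\sigma^*R^b\iota_*\V_\lambda$ and the virtual
sheaf
\[
\sum_{\mu,\tau}c_{\mu\tau}\,\pr^*\V'_\mu\otimes\sigma^*R^b\iota_*\V_\tau
\]
have the same trace of Frobenius at every closed point of $U'\times P_e$.}

\pf Extend the constant field so that the point $(h,h')$ is rational, and let
$C_f$ be the curve $f=hh'$. Since $e<d-e$, the curve $C_h$ is a component of $C_f$
of multiplicity one. The restriction map from $H^1(C_f)$ to the cohomology of the
normalized components is surjective. Its kernel has weight $0$ and its target has
weight $1$, so it has a Frobenius-equivariant section. Let $E\subset H^1(C_f)$ be
the image of $H^1(C_h)$ under this section. Classes in $E$ restrict to zero on
the other components.

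Let $T$ be the henselization of $P_d$ at $f$, and $T^\circ$ the preimage of $U_d$
in $T$. Proper base change gives a specialization map $E\to R^1\pi_*\Ql$ of lisse
sheaves on $T^\circ$, where $E$ is pulled back from the residue field. This map
respects cup products. It also respects the trace map of the flat family of
curves, which on $H^2(C_f)$ is the sum over the components weighted by their
multiplicities \cite[Exp.~XVIII]{SGA4}. It is therefore an isometric embedding.
So after the half Tate twist, the monodromy of $T^\circ$ lies in
$\Sp(E)\times\Sp(E^\perp)$, and acts on $E$ through the Galois group of the
residue field.

Let $\overline T^\circ$ be the same construction with the strict henselization.
For a representation $W_1$ of $\Sp(E)\times\Sp(E^\perp)$, consider the Frobenius
module $H^b(\overline T^\circ,W_1)$. It is additive in $W_1$. For
$W_1=V'_\mu\otimes V_\tau$, it is the tensor product of the stalk of $\V'_\mu$ at
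$h$ with the stalk of $R^b\iota_*\V_\tau$ at $f$. Moving the negative terms of
Lemma~\ref{L:branch} to the left gives an isomorphism of representations. Apply
$H^b(\overline T^\circ,-)$ to it and take traces. \qed

\smallskip
We will use two facts about plane curves of degree at least $3$, valid in every
characteristic. The geometric monodromy of the universal family is Zariski dense
in the symplectic group \cite[Thm.~11.4.9]{KS}, and the general member is
ordinary \cite{Il}.

\claim{Lemma}\label{L:level}
\emph{Let $\alpha\in\Ql^\times$. If $\V'_\mu\otimes\alpha^{\deg}$ is $w$-bounded on
a dense open subset of $U'$, then $|\mu|\le w$.}

\pf Choose an ordinary closed point of that open set, with residue field of size
$Q=q^s$. Let $\theta_1^{\pm1},\dots,\theta_{g'}^{\pm1}$ be its normalized
Frobenius eigenvalues. For every choice of signs,
$\alpha^s\prod_i\theta_i^{\pm\mu_i}$ is an algebraic integer. Hence $\alpha^s$ is
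algebraic, and all of its conjugates have absolute value at most $Q^{w/2}$.

We claim that $\alpha^sQ^{-|\mu|/2}$ is an algebraic integer. At finite places not
dividing $q$ this is clear, because $Q$ and the $\theta_i$ are units. At a place
dividing $q$, ordinarity lets us choose the signs so that each
$\sqrt Q\,\theta_i^{\pm1}$ is a unit. Then $\alpha^s\prod\theta_i^{\pm\mu_i}$ is a
unit times $\alpha^sQ^{-|\mu|/2}$, which proves the claim. A nonzero algebraic
integer has a conjugate of absolute value at least $1$, so
$Q^{(w-|\mu|)/2}\ge1$. \qed

\head{Proof of Theorem~\ref{T:van}}\label{P:van}
Suppose that $j\le e^2/2$ and $H^j(U_{d,\Fb},\V_\lambda)\ne0$. Put
$K=R\iota_*\V_\lambda$. By Lemma~\ref{L:lef} and proper base change, this
cohomology group injects into $R^j\pr_*\sigma^*K$, as a geometrically constant
sheaf on $U'$. So $R^j\pr_*\sigma^*K$ contains a sheaf $\beta^{\deg}$ of rank one.

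Stratify $U'\times P_e$ by smooth connected locally closed subschemes $Y$, on
which all the sheaves of Lemma~\ref{L:trace} are lisse. Shrinking $U'$, we may
assume that every stratum dominates $U'$. We also shrink $U'$ so that the
finitely many direct images below are lisse. Filter $\sigma^*K$ by its cohomology
sheaves, then by strata, and then by Jordan--H\"older series. We find that
$\beta^{\deg}$ is a constituent of $R^a(\pr|_Y)_!\mathcal F$, where $a+b=j$ and
$\mathcal F$ is a simple constituent of $\sigma^*R^b\iota_*\V_\lambda|_Y$.

By Lemma~\ref{L:trace} and Chebotarev's theorem, $\mathcal F$ is a constituent of
$\pr^*\V'_\mu\otimes\mathcal N$. Here $c_{\mu\tau}\ne0$, and $\mathcal N$ is a
simple constituent of $\sigma^*R^b\iota_*\V_\tau|_Y$. The image of $\pi_1(Y)$ in
$\pi_1(U')$ is open, so $\pr^*\V'_\mu$ is simple on $Y$. In characteristic zero, a
tensor product of simple representations is semisimple. Thus $\mathcal F$ is a
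direct summand of $\pr^*\V'_\mu\otimes\mathcal N$.

By the projection formula, $\beta^{\deg}$ is then a constituent of
$\V'_\mu\otimes\mathcal G$, for some simple constituent $\mathcal G$ of
$R^a(\pr|_Y)_!\mathcal N$. This tensor product is again semisimple, and $\V'_\mu$
is simple and self-dual. Hence
$\mathcal G\cong\V'_\mu\otimes\beta^{\deg}$.

On the other hand, Lemma~\ref{L:int} and \S\ref{D:bounded} show that
$\mathcal G(-|\tau|/2)$ is $(a+2b+2|\tau|)$-bounded. Lemma~\ref{L:level} now gives
$|\mu|\le2j+2rk$. By Lemma~\ref{L:branch},
\[
|\lambda|\le2j+5rk\le e^2+5rde<6rde,
\]
contrary to the hypothesis. \qed

\section{Betti numbers}\label{S:betti}

We now prove Theorem~\ref{T:betti}. The discriminant has degree $3(d-1)^2$, so
general estimates in terms of the degree give only $\exp(O(d^2\log d))$, which is
useless for fixed $q$. We follow Katz \cite{Ka} in reducing to Euler
characteristics of linear sections. To pass to characteristic zero we use a
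specialization principle of the kind developed by Wan and Zhang \cite{WZ}.
Bounding Euler characteristics by volumes of Newton polytopes is as in
\cite{AS}.

\claim{Lemma}\label{L:chi}
\emph{There is an absolute constant $C$ such that $|\chi(U_d\cap L)|\le C^{d^2}$
for every $d\ge3$ and every linear subspace $L\subset P_{d,\mathbb C}$.}

\pf Put $j=\dim L$, and let $Y_k\subset L\times(\PP^2)^k$ be the locus where
$f(x_1)=\dots=f(x_k)=0$. We first show that
\begin{equation}\label{E:Yk}
|\chi(Y_k)|\le4^{j+1}(112d^2)^k .
\end{equation}
Decompose $L\times(\PP^2)^k$ into fewer than $2^{j+1}7^k$ torus orbits $T$. On $T$,
the equation $f(x_t)=0$ is given by a polynomial $F_t$, of degree at most $1$ in
the coordinates of $f$ and at most $d$ in those of $x_t$. Put $\Psi=\sum w_tF_t$ on
$T\times\mathbb A^k$. The fibers of $\{\Psi=1\}\to T$ are empty over $Y_k$ and are
affine spaces elsewhere. So $\chi(Y_k\cap T)=\chi(T)-\chi(\Psi=1)$.

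Decompose $T\times\mathbb A^k$ into $2^k$ tori $T'$, of dimension at most $j+3k$.
To obtain \eqref{E:Yk}, it suffices to show that
$|\chi(T'\cap\{\Psi=1\})|\le2^{j+3k}d^{2k}$. We may assume that $\dim T'>0$. If
some $w_t$ vanishes on $T'$ while $x_t$ is not constant, the Euler characteristic
is $0$. Otherwise, let $l_t$ and $m_t$ denote the exponents of $w_t$ and $x_t$. The
exponents of $\Psi-1$ lie in the product of a standard simplex with the simplex
\[
m_t\ge0,\qquad |m_t|\le d\,l_t,\qquad \textstyle\sum l_t\le1 .
\]
The latter has normalized volume at most $d^{2k}$, so the product has normalized
volume at most $2^{j+3k}d^{2k}$. By Huh's theorem \cite{Hu},
$|\chi(T'\setminus\{\Psi=1\})|$ is the number of critical points, all isolated, of
$y^s(\Psi-1)^{s_0}$ for general exponents $(s,s_0)$, where $y$ denotes the
coordinates on $T'$. These points solve the equations
$s_i(\Psi-1)+s_0y_i\,\partial\Psi/\partial y_i=0$. The Bernstein--Kushnirenko
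theorem \cite{Be} bounds the number of isolated solutions by the normalized
volume. As $\chi(T')=0$, this proves \eqref{E:Yk}.

Now let $\varphi(f)$ be the Euler characteristic of the curve $f=0$, so that
$\int_L\varphi^k\,d\chi=\chi(Y_k)$. For smooth curves, $\varphi$ equals
$\chi_0=3d-d^2$. For reduced singular curves, it exceeds $\chi_0$ by the sum of the
Milnor numbers. For nonreduced curves, $\varphi\ge3d'-d'^2>\chi_0$, where $d'<d$ is
the degree of the reduction. In all cases $\varphi\le d+1$. So the indicator
function of $U_d$ is
\[
\prod_{i=1}^{d^2}\Bigl(1-\frac{\varphi-\chi_0}{i}\Bigr).
\]
Expand the product, integrate, and apply \eqref{E:Yk}:
\[
|\chi(U_d\cap L)|\le4^{j+1}\prod_{i=1}^{d^2}\Bigl(1+\frac{113d^2}{i}\Bigr)
=4^{j+1}\binom{114d^2}{d^2}\le C^{d^2}.\qed
\]

\head{Proof of Theorem~\ref{T:betti}}
Ignoring the Tate twist, $\V=\V_\lambda$ is lisse on $U_d$ over the Witt ring
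$\mathcal O=W(\Fb)$. Since $U_d$ is affine, only the degrees $j\le N$ occur. Fix
such a $j$. For a general linear subspace $L$, Deligne's generic base change
theorem identifies $(R\iota_*\V)|_L$ with the direct image of $\V$ from $U_d\cap L$.
So by Lemma~\ref{L:lef}, $H^j(U_{d,\Fb},\V)$ injects into $H^j(U_d\cap L,\V)$ for a
general $L$ of dimension $j$ over $\Fb$.

The lifts of $L$ to $\mathcal O$ are Zariski dense in the Grassmannian, so we may
choose one whose generic fiber is also general. Let $X$ be its intersection with
$U_d$. This is a smooth affine $\mathcal O$-scheme of relative dimension $j$, with
special fiber $X_s$ and generic fiber $X_\eta$. By Gabber's affine Lefschetz
theorem \cite{PS}, an affine scheme of finite type and dimension $j+1$ over a
strictly henselian excellent trait has no $\ell$-adic cohomology above degree
$j+1$. Thus $H^{j+2}(X,\V)=0$, and the Gysin sequence gives a surjection
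\[
H^{j+1}(X_\eta,\V)\longrightarrow H^j(X_s,\V)(-1).
\]
As $X_{\bar\eta}$ is affine of dimension $j$, the source is the group of inertia
coinvariants of $H^j(X_{\bar\eta},\V)(-1)$. Therefore
$\dim H^j(X_s,\V)\le\dim H^j(X_{\bar\eta},\V)$.

We may now work over $\mathbb C$. Let $X'$ be a general hyperplane section of
$X_{\bar\eta}$ (empty if $j=0$). The relative cohomology $H^*(X_{\bar\eta},X';\V)$
vanishes below degree $j$ by Lemma~\ref{L:lef}. It vanishes above degree $j$, and
surjects onto $H^j(X_{\bar\eta},\V)$, because both varieties are affine. Hence
\[
\dim H^j(X_{\bar\eta},\V)\le|\chi(X_{\bar\eta})-\chi(X')|\cdot\dim V_\lambda .
\]
Apply Lemma~\ref{L:chi} and sum over $j$. \qed

\section{A sieve over points and curves}\label{S:sieve}

It remains to treat the coefficients that are too short for
Theorem~\ref{T:van}. Put $\delta=2^{-18}$. Let $\E$ denote the average over all
$f\in S_d(\F_q)$, including $f=0$, and write $P_f=P_C$ when $f$ defines a smooth
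curve $C$. This section proves the following.

\claim{Proposition}\label{P:short}
\emph{For $|a|\le\delta d^2$,}
\[
\E\bigl(\mathbf 1_{f\text{ smooth}}\,[z^a]P_f\bigr)
=\frac{[z^a]B}{\zeta_{\PP^2}(3)}+O(q^{-d/600}).
\]

We sieve on $1$-jets, as in \cite{Po,VW}. Jets at more than about $d$ points can
be dependent, but only when many of the points lie on a curve of low degree. We
group the dependent terms according to that curve. Lemma~\ref{L:hull} is an
elementary variant of Cayley--Bacharach theorems of Lopez--Pirola \cite{LP} and
Banerjee \cite{Ba}; Banerjee used them to study error terms for the motive of
$U_d$.

\minor{Two facts about forms}
We identify a curve with its equation up to scalar, and we allow the empty curve.
First,
\begin{equation}\label{E:dims}
\dim S_k+\dim S_{d-k}-\dim S_d=1-k(d-k).
\end{equation}
Second, let $Y$ be a subscheme of a finite complete intersection of degrees $k_1$
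and $k_2$. The Koszul resolution shows that
\begin{equation}\label{E:ci}
\dim\operatorname{coker}\bigl(S_t\to H^0(\mathcal O_Y(t))\bigr)
\le h^2\bigl(\mathcal O_{\PP^2}(t-k_1-k_2)\bigr).
\end{equation}
The right side is $0$ if $t=k_1+k_2$, and at most $k_2^2/2$ if $t=k_1$.

Put $b=\lfloor(d-1)/4\rfloor\ge d/5$. Let $\gamma$ be a reduced curve of degree at
most $d/12$, and $\Sigma$ a set of at most $n\le2\delta d^2$ geometric points.
Define the \emph{hull} of $(\gamma,\Sigma)$ to be the greatest common divisor
$\Gamma$ of the forms of degree $b$ that vanish on $\gamma\cup\Sigma$.

\claim{Lemma}\label{L:hull}
\emph{\textup{(a)} We have $\gamma\mid\Gamma$ and $\deg\Gamma\le\deg\gamma+20n/d$.}

\emph{\textup{(b)} If $x\in\Sigma\setminus\Gamma$, then every $1$-jet at $x$ is the
jet of a form of degree $d$ that is divisible by $\gamma$ and singular at the other
points of $\Sigma$.}

\emph{\textup{(c)} If $\Sigma\subset\Gamma$, then $\Gamma$ is reduced, and it divides
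every form of degree at most $b$ that vanishes on $\gamma\cup\Sigma$.}

\pf Put $k=\deg\gamma\le b/2$ and $k'=\deg\Gamma$. Let $I$ be the space of forms in
the definition of $\Gamma$. Then $\dim I\ge\dim S_{b-k}-n>0$, and
$I\subset\Gamma S_{b-k'}$. So
\[
n\ge\dim S_{b-k}-\dim S_{b-k'}\ge(k'-k)(b-k)/2\ge(k'-k)d/20,
\]
which gives (a).

For (b), note that the elements of $I/\Gamma$ vanish on $\Sigma\setminus\Gamma$ and
have no common factor. Over $\Fb$, two of them are coprime. By \eqref{E:ci}, some
form of degree $2(b-k')$ vanishes at every point of $\Sigma\setminus\Gamma$ other
than $x$, and not at $x$. Multiply it by $\Gamma$ and square it. The result has
degree at most $4b\le d-1$, and its multiples of degree $d$ give all jets at $x$.

For (c), let $\Gamma'$ be a form of degree at most $b$ that vanishes on
$\gamma\cup\Sigma$. Then $\Gamma'S_{b-\deg\Gamma'}\subset I$, so
$\Gamma\mid\Gamma'$. In particular $\Gamma$ divides its own reduction. \qed

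\head{The expansion}
For a closed point $x$, define
\[
F_x(f)=\bigl(1-v^{\deg x}\mathbf 1_{f\text{ singular at }x}\bigr)
\prod_i\bigl(1-u_i^{\deg x}\mathbf 1_{f(x)=0}\bigr)^{-1}.
\]
This depends only on the $1$-jet of $f$ at $x$, and its mean over all jets is
$M_x$. So $\phi_x=F_x/M_x-1$ has mean zero. It involves only monomials in $(z,v)$
of degree at least $\deg x$. To remove curves with a component of low degree, we
use the weight
\[
G(f)=\sum_{\gamma\mid f,\ \deg\gamma\le d/12}\mu(\gamma).
\]
Here $\gamma$ runs over reduced curves over $\F_q$, and $\mu(\gamma)$ is $-1$ to
the number of irreducible components over $\F_q$.

On the small polydisc $|u_i|,|v|\le q^{-3}$, both $F_x-1$ and $\phi_x$ are
$O_r(q_x^{-3})$. So for every $f$ and every monomial $\mathfrak m$ in $(z,v)$ of
degree $n$, Cauchy's estimate gives
\begin{equation}\label{E:triv}
\Bigl|[\mathfrak m]\prod_xF_x(f)\Bigr|\le2q^{3n},\qquad
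\sum_\Sigma\Bigl|[\mathfrak m]\prod_{x\in\Sigma}\phi_x(f)\Bigr|\le2q^{3n},
\end{equation}
where $\Sigma$ runs over finite sets of closed points.

\claim{Lemma}\label{L:cluster}
\emph{Every coefficient of total degree $n\le2\delta d^2$ of
$\E\bigl(G\prod_x(1+\phi_x)\bigr)-1$ has absolute value at most $2q^{-d/512}$.}

\pf Fix a monomial $\mathfrak m$ of degree $n$. Its coefficient in
$\E(G\prod(1+\phi_x))$ is the sum of the terms
\[
t(\gamma,\Sigma)=\mu(\gamma)\,[\mathfrak m]\,
\E\Bigl(\mathbf 1_{\gamma\mid f}\prod_{x\in\Sigma}\phi_x\Bigr),
\]
where $\Sigma$ has total degree at most $n$. The hull $\Gamma$ of $(\gamma,\Sigma)$
is defined over $\F_q$. Suppose that some $x\in\Sigma$ lies off $\Gamma$. Apply
Lemma~\ref{L:hull}(b) to each geometric point over $x$. It shows that, among the
multiples of $\gamma$, the jet at $x$ is uniformly distributed and independent of
the jets at the rest of $\Sigma$. Then $t(\gamma,\Sigma)=0$. So we need only
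consider pairs with $\Sigma\subset\Gamma$. Put
\[
k_0=\lfloor12n/d\rfloor,\qquad k_1=k_0+\lfloor20n/d\rfloor\le32n/d\le d/12 .
\]

\emph{Large hulls.} If $\deg\Gamma>k_1$, then $\deg\gamma>k_0$ by
Lemma~\ref{L:hull}(a). By \eqref{E:dims} and \eqref{E:triv}, these terms contribute
at most
\[
2q^{3n}\sum_{k>k_0}q^{1-kd/2}\le4q^{1-d/4}.
\]

\emph{Small hulls.} For a reduced curve $\Gamma$ of degree $k\le k_1$, let
$T(\Gamma)$ be the sum of the terms with hull $\Gamma$. By Lemma~\ref{L:hull}(c),
the sum $\sum_{\Gamma'\mid\Gamma}T(\Gamma')$ consists of all the terms with
$\gamma\mid\Gamma$ and $\Sigma\subset\Gamma$. Hence it equals
$[\mathfrak m]\Phi_\Gamma$, where
\[
\Phi_\Gamma=\E\Bigl(\mathbf 1_{f\text{ coprime to }\Gamma}
\prod_{x\in\Gamma}F_x/M_x\Bigr).
\]
The empty curve has $\Phi_\Gamma=1$, which accounts for the $1$ in the statement.
If $n<d/32$, there are no other small hulls. So suppose that $n\ge d/32$. We claim
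that $\Phi_\Gamma$ is holomorphic near $\cD$, and that on $\cD$,
\begin{equation}\label{E:Phi}
|\Phi_\Gamma|\le C_r^{dk}q^{k^2/2}.
\end{equation}

We bound the three kinds of factors in turn. The curve $\Gamma$ has at most $2kq^s$
points over $\F_{q^s}$, and $M_x=1+O_r(q_x^{-11/8})$ on $\cD$. So
$\prod_{x\in\Gamma}|M_x|^{-1}\le2^k$. Next, if $f$ is coprime to $\Gamma$, it
vanishes at no more than $dk$ points of $\Gamma$. So the factors involving the $u_i$
contribute at most $2^{rdk}$.

Finally, the factors involving $v$ contribute at most $\sum|v|^{\deg\Sigma}$, summed
over the sets $\Sigma\subset\Gamma$ of closed points at which $f$ is singular. Fix
such a $\Sigma$, of degree $s$, for some $f_0$ coprime to $\Gamma$. The first order
neighborhood of $\Sigma$ meets $\Gamma$ in a scheme of length at least $2s$, which is
contained in the complete intersection of $f_0$ and $\Gamma$. By \eqref{E:ci}, a
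random $f$ is singular along $\Sigma$ with probability at most $q^{k^2/2-2s}$. The
average contribution is therefore at most
\[
q^{k^2/2}\prod_{x\in\Gamma}\bigl(1+q_x^{-15/8}\bigr)\le2^kq^{k^2/2}.
\]
This proves \eqref{E:Phi}.

Cauchy's estimate now gives $|[\mathfrak m]\Phi_\Gamma|\le C_r^{dk}q^{k^2/2-n/8}$. By
M\"obius inversion, $|T(\Gamma)|$ is at most $2^k$ times this bound. There are at most
$q^{3k_1^2}$ curves of degree at most $k_1$. Since $dk_1\le32n$ and
$k_1^2\le2048\delta n=n/128$, the nonempty small hulls contribute at most
\[
C_r^{\,n}q^{4k_1^2-n/8}\le q^{-n/16}\le q^{-d/512}.\qed
\]

\smallskip
We will truncate the sieve at $m=\lfloor\delta d^2\rfloor$ singular points. The next
lemma controls the cost.

\claim{Lemma}\label{L:tail}
\emph{The proportion of $f\in S_d(\F_q)$ that are geometrically integral with at least
$m$ geometric singular points is at most $C^{d^2}q^{-m/2}$, for an absolute constant
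$C$.}

\pf Work over $\Fb$, and put $n_0=\dim S_d$. Let $Y\subset S_d\times(\PP^2)^m$
parametrize integral forms $f$ together with $m$ distinct ordered singular points. We
bound the dimension and the degree of its image in $S_d$.

Let $(f,\Sigma)$ be a point of $Y$. The hull $\Gamma$ of $(\varnothing,\Sigma)$ has
degree $k\le20m/d$. The first order neighborhoods of the points of $\Sigma\cap\Gamma$
lie in the complete intersection of $f$ and $\Gamma^2$. By \eqref{E:ci} and
Lemma~\ref{L:hull}(b), being singular along $\Sigma$ imposes at least
$3m-2k^2\ge5m/2$ linear conditions on $S_d$. So $\dim Y\le n_0-m/2$.

Choose an affine chart $\mathbb A^2$ such that $S_d\times\mathbb A^{2m}$ meets every
component of $Y$. In this chart, $Y$ is open in a locus defined by equations that are
linear in $f$ and have degree at most $d$ on $\mathbb A^{2m}$. These equations define a
linear section of $\PP^{n_0}\times\PP^{2m}$ embedded by $\mathcal O(1,d)$. By the
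refined B\'ezout theorem \cite[Ex.~12.3.1]{Fu}, the degrees of the components of $Y$
sum to at most $\binom{n_0+2m}{2m}d^{2m}$.

The map $Y\to S_d$ is quasi-finite, and each nonempty fiber has at least $m!$ points.
So the degrees of the components of the closure of its image sum to at most
\[
2^{n_0+2m}d^{2m}/m!\le2^{n_0+2m}\exp(d^2)\le C^{d^2}.
\]
Finally, an irreducible affine variety $X$ over $\Fb$ has at most
$\deg X\cdot q^{\dim X}$ points with coordinates in $\F_q$, as one sees by slicing with
coordinate hyperplanes. \qed

\head{Proof of Proposition~\ref{P:short}}
For a power series $\Phi(z,v)$, put $\Lambda(\Phi)=\sum_{s=0}^m[z^av^s]\Phi$. Let
\[
R=D(z)\prod_i(1-u_i)(1-qu_i),\qquad
\Lambda_f=\Lambda\Bigl(R\prod_xF_x(f)\Bigr).
\]
We have $R\prod F_x=RM\prod(1+\phi_x)$ and $RM=\widetilde A\prod_{i<j}(z_i-z_j)$. By
Lemma~\ref{L:euler}, the coefficients of $RM$ in degree $n$ are at most $q^{r^2-n/8}$.
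Only $d^{O(r)}$ monomials are involved in $\Lambda$, and all have degree at most
$2\delta d^2$. So Lemma~\ref{L:cluster} gives
\begin{equation}\label{E:sieved}
\E\bigl(G(f)\Lambda_f\bigr)=\Lambda(RM)+O(q^{-d/600})
=\frac{[z^a]B}{\zeta_{\PP^2}(3)}+O(q^{-d/600}).
\end{equation}
It remains to compare $G(f)\Lambda_f$ with
$\mathbf 1_{f\text{ smooth}}[z^a]P_f$.

Call $f$ \emph{exceptional} if it is zero, or has a factor over $\F_q$ with degree in
$(d/12,d/2]$, or is irreducible but not geometrically irreducible. Such an $f$ is not
smooth. By \eqref{E:dims}, the second case has probability at most $dq^{1-d^2/24}$. In
the third case, $f$ is a scalar times the norm of a form of degree $d/t$ over $\F_{q^t}$
with $t\ge2$, which has probability at most $dq^{2-d^2/4}$. We have $|G(f)|\le2^d$ for
$f\ne0$, and $|G(0)|\le q^{d^2/48}$. Also $|\Lambda_f|\le q^{7\delta d^2}$ by
\eqref{E:triv}. So the exceptional forms contribute $O(q^{-d^2/40})$ to
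\eqref{E:sieved}.

Suppose that $f$ is not exceptional. Let $f'$ be the product of its distinct irreducible
factors of degree at most $d/12$. Then $\deg f'\le d/12$, since otherwise some partial
product would have degree in $(d/12,d/6]$. So $G(f)=0$ unless $f'=1$. If $f'=1$, then
$G(f)=1$ and $f$ is irreducible, hence geometrically integral.

For geometrically integral $f$, with zeta function $Z_f$,
\[
R\prod_xF_x(f)=D(z)\prod_i\bigl((1-u_i)(1-qu_i)Z_f(u_i)\bigr)
\prod_{x\text{ singular}}(1-v^{\deg x}).
\]
The last product has degree equal to the number of geometric singular points, which is
at most $g$. At $v=1$ it is the indicator of smoothness. So
$\Lambda_f=\mathbf 1_{f\text{ smooth}}[z^a]P_f$ unless $f$ has more than $m$ singular
points. In any case, $(1-u)(1-qu)Z_f(u)$ is a polynomial of degree at most $2g$ whose
inverse roots have absolute value at most $\sqrt q$ \cite{AP}. Hence
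$|\Lambda_f|\le C_r^{d^2}$. By Lemma~\ref{L:tail}, the forms with more than $m$ singular
points contribute at most $C_r^{d^2}q^{-m/2}\le q^{-m/4}$. \qed

\section{Moments}\label{S:end}

\head{Proof of Theorem~\ref{T:mom}}
Write $\langle\,\cdot\,\rangle$ for the average over $U_d(\F_q)$. For
$a^0=(r-1,\dots,1,0)$, both $[z^{a^0}]P_C$ and $[z^{a^0}]B$ equal $1$. So
Proposition~\ref{P:short} shows that the proportion of smooth forms is
$\zeta_{\PP^2}(3)^{-1}+O(q^{-d/600})$. In particular $\#U_d(\F_q)\ge q^N/2$. Dividing by
this proportion and using \eqref{E:Bbound}, we get
\begin{equation}\label{E:low}
\bigl\langle[z^a]P_C\bigr\rangle=[z^a]B+O(q^{r^2-d/600})
\qquad\text{for }|a|\le\delta d^2 .
\end{equation}

Now let $a$ be an index in \eqref{E:expand} with $|a|>\delta d^2$. The partition
$\lambda$ in \eqref{E:cauchy} has $|\lambda|\ge\delta d^2/2$. So Theorem~\ref{T:van}
applies with $e=\lfloor\delta d/(12r)\rfloor$. The sheaf $\V_\lambda$ is self-dual and
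pure of weight $0$. Hence $H^{2N-j}_c(U_{d,\Fb},\V_\lambda)$ vanishes for $j\le e^2/2$,
and for every $j$ its Frobenius eigenvalues have absolute value at most $q^{N-j/2}$
\cite{De}. Also $\dim V_\lambda\le4^{gr}$, because $V_\lambda$ occurs in a tensor product
of $r$ exterior powers of the standard representation. The trace formula and
Theorem~\ref{T:betti} give
\begin{equation}\label{E:high}
\bigl|\bigl\langle[z^a]P_C\bigr\rangle\bigr|\le2\,C^{d^2}4^{gr}q^{-e^2/4}\le q^{-e^2/8},
\end{equation}
since $e^2$ is at least a positive multiple of $d^2/r^2$ and $q$ is large in terms of
$r$.

Average \eqref{E:expand} and subtract \eqref{E:mainterm}. The indices with
$|a|\le\delta d^2$ occur in both sums, and are handled by \eqref{E:low}. The other indices
of \eqref{E:expand} are handled by \eqref{E:high}, and those of \eqref{E:mainterm} by
\eqref{E:Bbound}. Using \eqref{E:sbound}, the difference is at most
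\[
d^{O(r^2)}q^{r^2}\bigl(q^{-d/600}+q^{-e^2/8}+q^{-\delta d^2/16}\bigr).
\]
This is at most $q^{-d/1000}$ once $d$ is large in terms of $r$. \qed

\head{Proof of Corollary~\ref{C:central}}
Take $Q_r(g)=\sum_a([z^a]B)\,s_a(1,\dots,1)$. Put $l_i=g+r-a_i$. By the Weyl dimension
formula,
\[
s_a(1,\dots,1)=\kappa\prod_il_i\prod_{i<j}(l_i^2-l_j^2),
\]
where $\kappa$ depends only on $r$. This is a polynomial in $g$ of degree $r(r+1)/2$. Its
coefficients are polynomials in $a$, so by \eqref{E:Bbound}, $Q_r$ is a polynomial in $g$.

The leading coefficient of $s_a(1,\dots,1)$ is a fixed multiple of
$\prod_{i<j}(a_i-a_j)$. Apply the operator $\prod_{i<j}(z_i\partial_i-z_j\partial_j)$ to
$B=A\prod_{i<j}(z_i-z_j)$ and evaluate at $(1,\dots,1)$. Only the terms in which no
derivative falls on $A$ survive, so
\[
\sum_{a_1>\dots>a_r\ge0}([z^a]B)\prod_{i<j}(a_i-a_j)
=A(1,\dots,1)\prod_{i<j}(a^0_i-a^0_j).
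\]
Thus $Q_r(g)$ has the same leading term as $A(1,\dots,1)\,s_{a^0}(1,\dots,1)$. The last
factor is the dimension of the representation of $\Sp_{2r}$ with highest weight
$(g,\dots,g)$. Its leading term is $(2g)^{r(r+1)/2}\prod_{j=1}^rj!/(2j)!$. \qed

\end{document}
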